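\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Collision of bubbles]{Finite time collision of bubbles for the three dimensional energy critical heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper concerns the energy critical heat equation in three space dimensions,
\[
u_t=\Delta u+u^5\ \text{ in }\R^3\times(0,T),\qquad u(\cdot,0)=u_0 .
\]
For every $N\ge2$ we find $u_0\in C_c^\infty(\R^3)$ for which $N$ bubbles collide at one point in finite time. The bubbles have width of order $(T-t)^2$ and sit at the vertices of a regular polygon with radius of order $T-t$. The rest of the solution converges uniformly and in the energy norm. Radial solutions with bounded energy norm are known to blow up with exactly one bubble. Without radial symmetry, a single blow-up point can thus carry any number of them.
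\end{abstract}
\maketitle

\section{Introduction}

Let $p>1$. A solution of the Fujita equation
\begin{equation}\label{F}
u_t=\Delta u+|u|^{p-1}u\quad\text{in }\R^n\times(0,T),\qquad u(\cdot,0)=u_0\in L^\infty(\R^n),
\end{equation}
either exists for all times or becomes unbounded at a finite time $T$. In the second case the blow-up is of type I if $(T-t)^{1/(p-1)}\|u(\cdot,t)\|_\infty$ stays bounded, and of type II otherwise. We refer to \cite{QS} for the general theory.

Below the Sobolev exponent $p_S=\frac{n+2}{n-2}$ only type I occurs \cite{GK,GMS}. At $p=p_S$ a solution may also blow up by concentrating a rescaled steady state, called a bubble. Filippas, Herrero and Vel\'azquez \cite{FHV} predicted such solutions for $3\le n\le6$. They were constructed in \cite{S} for $n=4$, in \cite{DMW5,H5} for $n=5$, and in \cite{H6} for $n=6$. For $n=3$, del Pino, Musso, Wei, Zhang and Zhou \cite{DMWZZ} obtained the rates $\|u\|_\infty\sim(T-t)^{-k}$, $k\ge1$. For $n\ge7$, Wang and Wei \cite{WW} excluded type II blow-up of nonnegative solutions.

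\medskip

In each of these constructions a blow-up point carries a single bubble. Soliton resolution \cite{A1,A2} allows several bubbles at the same point, and in infinite time this does happen \cite{DMWt}. Whether it happens in finite time is a basic question about the structure of singularities. For radial solutions bounded in $\dot H^1$ the answer is negative in every dimension. T.~Kim \cite{K} proved that there is exactly one bubble if $n=3,4,5$. Jeong and Kim \cite{JeK} and Kim and Merle \cite{KM1} proved that such solutions are global if $n=6$ and $n\ge7$, respectively. Without symmetry, Kim and Merle \cite{KM2} study multi-bubble dynamics for $n\ge7$ under the assumption that the bubbles do not collide.

\medskip

We show here that for $n=3$, $p=5$, any number of bubbles can collide in finite time. Let
\[
w(y)=3^{1/4}(1+|y|^2)^{-1/2},\qquad \Delta w+w^5=0 .
\]
For $N\ge2$ and $1\le j\le N$ put
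\[
e_j=\Big(\cos\tfrac{2\pi(j-1)}N,\ \sin\tfrac{2\pi(j-1)}N,\ 0\Big),\qquad s=\sum_{j\ne1}\frac1{|e_j-e_1|}.
\]
A function is called \emph{symmetric} if it is even in $x_2$ and in $x_3$, and invariant under the rotation by $2\pi/N$ about the $x_3$-axis. On $\dot H^1\cap L^\infty(\R^3)$ we use the norm $\|f\|_*=\|\nabla f\|_2+\|f\|_\infty$.

\begin{theorem}\label{main}
Let $n=3$, $p=5$ and $N\ge2$. Let $u_*\in C_c^\infty(\R^3)$ be symmetric with $u_*(0)<0$, and let $\varepsilon>0$. There is a symmetric $u_0\in C_c^\infty(\R^3)$ such that the solution of \eqref{F} blows up at a time $T<\varepsilon$ and has the form
\[
u(x,t)=\sum_{j=1}^N\mu(t)^{-\frac12}\,w\Big(\frac{x-d(t)e_j}{\mu(t)}\Big)+\psi(x,t).
\]
As $t\to T$, the remainder $\psi(\cdot,t)$ converges in the norm $\|\cdot\|_*$ to a function $\psi_T$ with $\|\psi_T-u_*\|_*<\varepsilon$ and $b_T:=-\psi_T(0)>0$. Moreover,
\[
d(t)=\frac{8b_T^2}{\sqrt3\,\pi s}\,(T-t)\,(1+o(1)),\qquad
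\mu(t)=\frac{b_T^2}{\sqrt3\,s^2}\,d(t)^2\,(1+o(1)).
\]
In particular, $u$ is bounded in $\dot H^1$, the origin is its only blow-up point, and
\[
(T-t)\|u(\cdot,t)\|_\infty\to\frac{3\pi s^2}{8b_T^3},\qquad
|\nabla u(\cdot,t)|^2dx\rightharpoonup|\nabla\psi_T|^2dx+N\|\nabla w\|_2^2\,\delta_0 .
\]
\end{theorem}

Thus the one-bubble theorem of \cite{K} fails in $\R^3$ without radial symmetry, and the energy lost at a single point can be any multiple of the energy of $w$. We are not aware of an earlier solution of \eqref{F} in which bubbles collide in finite time. The $L^\infty$ rate agrees with the case $k=1$ of \cite{DMWZZ}, but the mechanism is different. There the remainder vanishes at the blow-up point. Here its nonzero value drives the collapse. We make no claim about $n\ge4$ or about perturbations that break the symmetry.

\medskip

The proof does not use the gluing scheme of \cite{DMWZZ}, and no nonlocal equation has to be solved. It rests on an $L^2$ estimate for $v=u_t$, which solves the linearized equation exactly. A mild bound on $\|v\|_2$ lets us treat \eqref{F} as an elliptic equation, which determines the shape of $u$ and forces $\mu\sim d^2$. The law for $d$ then comes from a moment of the energy density. Among symmetric functions the linearized operator has two strongly unstable directions. One is the usual one, with rate $\mu^{-2}$. The other has rate $d^{-2}$ and is created by the interaction. Up to these two directions, $\|v\|_2^2$ grows at most logarithmically, and two parameters in the initial data remove them.

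Several ingredients are borrowed. Modulated energy estimates above the $\dot H^1$ level appear in \cite{S,CMR,KM1}, and the interaction law between bubbles in \cite{KM2}. A weighted energy identity is used to follow concentration in \cite{W}. The second unstable mode is modelled on the Laplacian with point interactions \cite{AGHH}. The final topological argument is of the kind used in \cite{CMM}.

\medskip

Several bubbles concentrating at one point in finite time have been found in other critical problems. Martel and Rapha\"el \cite{MR} treat the mass critical Schr\"odinger equation, also with a regular polygon. Collot, Ghoul, Masmoudi and Nguyen \cite{CGMN} treat the Keller--Segel system, and Jendrej and Krieger \cite{JK} treat wave maps.

\medskip

Sections \ref{s2}--\ref{s6} contain the proof of Theorem \ref{main}. Two coercivity lemmas are proved in the Appendix.

\section{First approximation and matching}\label{s2}

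We fix $N$ and $u_*$, and put $b=-u_*(0)>0$. Constants, including those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on $N$ and $u_*$. The number $d_0>0$ is taken as small as needed. We write $\ip\cdot\cdot$ for the product in $L^2(\R^3)$. We fix a smooth radial $\eta$ with $0\le\eta\le1$, $\eta=1$ in $B_1$ and $\eta=0$ outside $B_2$.

We use the standard local theory \cite{QS}. For $u_0\in C_c^\infty$ there is a unique maximal solution, which lies in $C^1([0,T);H^k)$ for every $k$. It inherits the symmetries of $u_0$ and depends continuously on $u_0$ on compact time intervals. If $T<\infty$, then $\|u(t)\|_\infty\to\infty$ as $t\to T$.

\subsection{Approximate solutions}

Let
\[
L_0=-\Delta-5w^4,\qquad Z_0(y)=\frac{|y|^2-1}{(1+|y|^2)^{3/2}} .
\]
The following facts are classical \cite{R,DM}. The kernel of $L_0$ in $\dot H^1$ is spanned by $Z_0,\partial_1w,\partial_2w,\partial_3w$. On $L^2$, the operator $L_0$ has exactly one negative eigenvalue $-\lambda_0$, which is simple. Its eigenfunction $Z_-$, normalized by $\|Z_-\|_2=1$, is smooth and radial, and decays exponentially together with its derivatives.

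With $\cE[u]=\frac12|\nabla u|^2-\frac16u^6$, direct computation gives
\[
\int w^5=4\pi3^{1/4},\qquad\int5w^4Z_0=4\pi,\qquad E_0:=\int\cE[w]=\int(\partial_1w)^2=\frac{\sqrt3\,\pi^2}4 .
\]
We fix $P_0,P_1\in C_c^\infty(B_1)$, with $P_0$ radial and $P_1$ equal to $y_1$ times a radial function, such that
\[
\int P_0Z_0=1,\qquad\int P_0Z_-=0,\qquad\int P_1\,\partial_1w=1 .
\]

For $0<\mu<d$ put $\xi_j=de_j$, $r_j=|x-\xi_j|$, $\rho_j=(\mu^2+r_j^2)^{1/2}$ and $\rho=\min_j\rho_j$. With $q=3^{1/4}\mu^{1/2}$, the first approximation is
\[
U=\sum_{j=1}^Nw_j,\qquad w_j=\mu^{-1/2}w\Big(\frac{x-\xi_j}\mu\Big)=\frac q{\rho_j},\qquad V_j:=5w_j^4=\frac{15\mu^2}{\rho_j^4}.
\]
Symmetric quantities need only be estimated in the convex wedge $\Omega=\{r_1\le r_j\text{ for all }j\}$. There $\rho=\rho_1$, and $r_j\gtrsim d+\rho$ for $j\ne1$. With $\delta=\frac14\sin\frac\pi N$, the wedge contains the ball
\[
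B=B(\xi_1,4\delta d)\subset B(0,2d).
\]
We often use that $\|\rho^{-\gamma}\|_2\asymp\mu^{3/2-\gamma}$ for $\gamma>3/2$.

\subsection{Matching}

This subsection is formal and is not used in the proof. Suppose that $u\approx U-b$ near the origin. The first bubble feels the field $u-w_1$, whose value at $\xi_1$ is about $sq/d-b$. The scale $\mu$ is in equilibrium when this value is zero, so $q=bd/s$. The gradient of the same field pulls the bubble towards the others:
\[
E_0\,d'=-2\pi s\,\frac{q^2}{d^2}=-\frac{2\pi b^2}s .
\]
Hence $d$ reaches zero in finite time. In dimension $n$ the same reasoning gives $d'\sim-b^2d^{\,n-3}$, which singles out $n=3$.

\subsection{Admissible functions}

Let $u$ be symmetric and belong to $H^k$ for all $k$. Given $\mu$ and $d$, put
\[
\psi=u-U,\qquad\phi=u-w_1,\qquad v=\Delta u+u^5 .
\]
We call $(u,\mu,d)$ \emph{admissible} if
\begin{equation}\label{adm}
d\le2d_0,\qquad\frac b2\le\frac{sq}d\le2b,\qquad\|\psi-u_*\|_*\le1,\qquad\|v\|_2\le M:=d^{-1/20},
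\end{equation}
and
\begin{equation}\label{orth}
\int\phi(\xi_1+\mu y)P_i(y)\,dy=0,\qquad i=0,1 .
\end{equation}
For an admissible triple, $q\asymp d$ and $\mu\asymp d^2$. In $\Omega$ we have
\begin{equation}\label{rough}
w_1\asymp\frac d\rho,\qquad|\phi|\lesssim|\psi|+\frac d{d+\rho}\lesssim1 .
\end{equation}
We also need a local size of $v$. Let
\[
\sigma=1+\frac\rho d,\qquad m=1+\|v/\sigma\|_2\lesssim M .
\]
Note that $\sigma\lesssim1$ in $B(0,2d)$.

A solution of \eqref{F} is \emph{admissible} on a time interval if there are $C^1$ functions $\mu(t),d(t)$ such that $(u(t),\mu(t),d(t))$ is admissible at each time. In that case $v=u_t$.

\section{Inner and outer estimates}

By the Sobolev and Morrey inequalities, if $\zeta\in\dot H^1$ and $\Delta\zeta\in L^2$, then
\begin{equation}\label{morrey}
\|D^2\zeta\|_2+\|\nabla\zeta\|_6+\sup_{x\ne x'}\frac{|\zeta(x)-\zeta(x')|}{|x-x'|^{1/2}}\lesssim\|\Delta\zeta\|_2 .
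\end{equation}
The next lemma is proved in the Appendix. It allows an additive constant, and this is what produces the matching condition.

\begin{lemma}\label{H2}
Let $\zeta$ be the sum of a constant and a function in $\dot H^1$. Assume that $\Delta\zeta\in L^2$ and that $\zeta$ is even in $y_2$ and $y_3$. Then
\[
\|\Delta\zeta\|_2+|\zeta(0)|\lesssim\|L_0\zeta\|_2+\Big|\int\zeta P_0\Big|+\Big|\int\zeta P_1\Big| .
\]
\end{lemma}

\begin{prop}\label{ell}
Every admissible triple satisfies
\begin{gather}
|\phi|\lesssim\min\{1,\ m\rho/d\}\quad\text{in }\Omega,\label{inner}\\
\|\Delta\psi\|_2\lesssim m,\qquad\frac{sq}d=-\psi(0)+O(Md^{1/2}),\label{outer}\\
|5u^4-V_1|\lesssim1+\frac{md^2}{\rho^2}\ \text{ in }\Omega,\qquad
\Big|5u^4-\sum_jV_j\Big|\lesssim1+\frac{md^2}{\rho^2}\ \text{ in }\R^3 .\label{pot}
\end{gather}
\end{prop}

\begin{proof}
In $B$ we have $|\phi|\lesssim1\lesssim w_1$. Therefore
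\[
\Delta\phi+V_1\phi=v-Q,\qquad|Q|\lesssim w_1^3|\phi|\quad\text{in }B.
\]
Put $A=\|\Delta\phi\|_{L^2(B)}+\mu^{-1/2}|\phi(\xi_1)|$. Let $\zeta_0$ be the Newtonian potential with $\Delta\zeta_0=1_B\Delta\phi$. Then $\|\zeta_0\|_\infty\lesssim d^{1/2}A$. So $\phi-\zeta_0$ is harmonic in $B$ and bounded there by $C(1+d^{1/2}A)$.

Set $\zeta=\zeta_0+(\phi-\zeta_0)(\xi_1)$, so that $\zeta(\xi_1)=\phi(\xi_1)$. The gradient estimate for harmonic functions and \eqref{morrey} give
\begin{equation}\label{zeta}
|\phi-\zeta|\lesssim(1+d^{1/2}A)\frac\rho d\ \text{ in }B,\qquad|\zeta|\lesssim A\rho_1^{1/2}\ \text{ in }\R^3 .
\end{equation}
The function $\zeta$ solves
\[
\Delta\zeta+V_1\zeta=1_B\big(v-Q-V_1(\phi-\zeta)\big)+1_{B^c}V_1\zeta .
\]
Since $\mu\asymp d^2$, we have
\[
\|V_1\rho_1/d\|_2\lesssim1,\qquad\|w_1^3\rho_1^{1/2}\|_2+\|w_1^3\rho_1/d\|_2\lesssim d,\qquad\|V_1\rho_1^{1/2}\|_{L^2(B^c)}\lesssim d^2 .
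\]
Hence $\|\Delta\zeta+V_1\zeta\|_2\lesssim m+d^{1/2}A$. By \eqref{orth} and \eqref{zeta}, also
\[
\mu^{-1/2}\Big|\int\zeta(\xi_1+\mu y)P_i(y)\,dy\Big|\lesssim1+d^{1/2}A .
\]
Lemma \ref{H2}, applied to $\zeta(\xi_1+\mu\,\cdot)$, yields $A\lesssim m+d^{1/2}A$. Thus $A\lesssim m$. As $\rho^{1/2}\lesssim\rho/d$, estimate \eqref{inner} in $B$ follows from \eqref{zeta}. In $\Omega\setminus B$ it follows from \eqref{rough}.

Next, $\Delta\psi=v-(u^5-\sum_jw_j^5)$. In $\Omega$,
\[
\Big|u^5-\sum_jw_j^5\Big|\lesssim w_1^4|\phi|+|\phi|^5+\sum_{j\ne1}w_j^5\lesssim\frac{md^3}{\rho^3}+|\psi|^5+\frac{d^5}{(d+\rho)^5}.
\]
The function $\psi$ is bounded in $L^6\cap L^\infty$, so the right side is $O(m)$ in $L^2$. To control $v$ on the whole space we use \eqref{adm}, and we obtain
\begin{equation}\label{lap}
\|\Delta\psi-v\|_2\lesssim m,\qquad\|\Delta\psi\|_2\lesssim M .
\end{equation}
This is the precise meaning of the first bound in \eqref{outer}: it holds for $\Delta\psi-v$, and only \eqref{lap} is used below.

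Further, $\phi(\xi_1)=\psi(\xi_1)+sq/d+O(d^2)$. We have $|\phi(\xi_1)|\lesssim md$ by \eqref{inner}, and $|\psi(\xi_1)-\psi(0)|\lesssim Md^{1/2}$ by \eqref{morrey} and \eqref{lap}. This proves the second part of \eqref{outer}.

Finally, $|5u^4-V_1|\lesssim w_1^3|\phi|+\phi^4$, and $V_j\lesssim1$ in $\Omega$ for $j\ne1$. This gives \eqref{pot}.
\end{proof}

\section{The reduced equation for $d(t)$}

\subsection{The force on the bubbles}

Define
\[
\Phi(x)=\sum_j(e_j\cdot x)\,\eta\Big(\frac{x-\xi_j}{\delta d}\Big),\qquad X=\nabla\Phi,\qquad\Theta_0=X\cdot\nabla u .
\]
The functions $\Phi$ and $\Theta_0$ are symmetric and supported in $B(0,2d)$. We have $X=e_j$ where $r_j\le\delta d$, and $|D^kX|\lesssim d^{-k}$. Both $DX$ and $\partial_d\Phi$ are supported in
\[
\cA=\bigcup_j\{\delta d\le r_j\le2\delta d\},
\]
and $|\partial_d\Phi|\lesssim1$.

By \eqref{morrey}, \eqref{lap} and H\"older's inequality, $\|\nabla\psi\|_{L^2(B(0,2d))}\lesssim Md$. Since $\phi=\psi+\sum_{j\ne1}w_j$, it follows that
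\begin{equation}\label{ann}
\begin{gathered}
\|\nabla\phi\|_{L^2(B)}+\|\nabla u\|_{L^2(\cA)}\lesssim d^{1/2},\qquad\|D^2u\|_{L^2(\cA)}\lesssim d^{-1/2},\\
\|u\|_{L^\infty(\cA)}\lesssim1,\qquad\|\Theta_0-\partial_1w_1\|_{L^2(\Omega)}\lesssim d^{1/2}.
\end{gathered}
\end{equation}
In particular $\|\Theta_0\|_2\asymp1$.

\begin{lemma}\label{force}
For an admissible triple, $\ip v{\Theta_0}=2\pi Ns\,q^2/d^2+O(Md^{1/2})$.
\end{lemma}

\begin{proof}
First, $\int u^5X\cdot\nabla u=-\frac16\int u^6\dv X=O(d^2)$. For any smooth $f$,
\[
\int\Delta f\;X\cdot\nabla f=\int_{\cA}\Big(\tfrac12|\nabla f|^2\dv X-DX(\nabla f,\nabla f)\Big).
\]
Replacing $f=u$ by $f=U$ changes the right side by $O(d^{-1}\cdot Md\cdot d^{1/2})$. By symmetry we get
\[
\ip v{\Theta_0}=-N\int w_1^5\,X\cdot\nabla U+O(Md^{1/2}).
\]

Where $r_1\ge\delta d$ we have $w_1\lesssim1$, so this region contributes $O(d^2)$. In the ball $r_1\le\delta d$ we have $X=e_1$, and $w_1^5\partial_1w_1$ has integral zero there. Since $e_1\cdot(e_1-e_j)=\frac12|e_1-e_j|^2$, in this ball
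\[
\sum_{j\ne1}\partial_1w_j=-\frac{sq}{2d^2}+O\Big(\frac\rho{d^2}\Big).
\]
It remains to note that $\int_{r_1\le\delta d}w_1^5=4\pi q+O(d^3)$ and $\int w_1^5\rho_1\lesssim d^3$.
\end{proof}

\subsection{The parameters}

\begin{lemma}\label{mod}
Let $u$ be a solution such that $(u(t_0),\mu_0,\bar d)$ is admissible. For $t$ near $t_0$, the conditions \eqref{orth} determine $C^1$ functions $(\mu(t),d(t))$ near $(\mu_0,\bar d)$. They depend continuously on the solution. Along an admissible solution,
\[
|\mu'|+|d'|\lesssim m .
\]
\end{l!emma}

\begin{proof}
The conditions read $G_i:=\int(u-w_1)P_i((x-\xi_1)/\mu)\,dx=0$. At an admissible triple $|\phi|\lesssim1$ on the support of the integrand. Hence
\[
\partial_\mu G_i=-\tfrac{3^{1/4}}2\mu^{3/2}\int Z_0P_i+O(\mu^2),\qquad
\partial_dG_i=\mu^{3/2}\int\partial_1w\,P_i+O(\mu^2),
\]
and $|\partial_tG_i|\lesssim\mu^{3/2}m$. The leading matrix is diagonal and invertible, so the implicit function theorem applies.
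\end{proof}

\begin{prop}\label{law}
Along an admissible solution, the moment $D=(NE_0)^{-1}\int\Phi\,\cE[u]$ satisfies
\begin{equation}\label{Dlaw}
D=d+O(d^{3/2}),\qquad D'=-\frac{2\pi s}{E_0}\frac{q^2}{d^2}+O(Md^{1/2})\le-c<0 .
\end{equation}
Moreover, for $t\le t'$,
\begin{equation}\label{psi}
\|\psi(t')-\psi(t)\|_*\lesssim d(t)^{3/20}.
\end{equation}
\end{prop}

\begin{proof}
In $B$ we have $|\Phi|\lesssim d$, $|\Phi-d|\lesssim r_1$ and
\[
\|\cE[u]-\cE[w_1]\|_{L^1(B)}\lesssim\|\nabla\phi\|_{L^2(B)}+\|\phi\|_{L^6(B)}\lesssim d^{1/2}.
\]
Also $|\cE[w_1]|\lesssim d^2\rho_1^{-4}$ in $\R^3$. Hence $\int_B\Phi\,\cE[u]=E_0d+O(d^{3/2})$, which is the first claim.

Differentiating and integrating by parts,
\[
NE_0D'=-\ip v{\Theta_0}-\int\Phi v^2+d'\int_{\cA}\partial_d\Phi\;\cE[u].
\]
The last two terms are $O(M^2d)$, by \eqref{ann} and Lemma \ref{mod}. Now Lemma \ref{force} and \eqref{adm} give \eqref{Dlaw}.

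For \eqref{psi} we use the heat semigroup bounds
\[
\|e^{\tau\Delta}f\|_*\lesssim\tau^{-3/4}\|f\|_2\quad(\tau\le1),\qquad
\|e^{\tau\Delta}f\|_*\lesssim(\tau^{-3/2}+\tau^{-5/4})\|f\|_1\quad(\tau>0).
\]
Let $F(t)=e^{d(t)\Delta}u(t)$. Then
\[
F-\psi=\int_0^de^{\tau\Delta}\Delta\psi\,d\tau+\sum_j\int_d^\infty e^{\tau\Delta}w_j^5\,d\tau,\qquad
F'=e^{d\Delta}\Big(v+d'\Delta\psi-d'\sum_jw_j^5\Big).
\]
Since $\|w_j^5\|_1\lesssim d$, estimate \eqref{lap} gives
\[
\|F-\psi\|_*\lesssim Md^{1/4}=d^{1/5},\qquad\|F'\|_*\lesssim M^2d^{-3/4}=d^{-17/20}.
\]
By \eqref{Dlaw}, $d(t')\lesssim d(t)$ and $\int_t^{t'}d^{-17/20}\lesssim D(t)^{3/20}$. This proves \eqref{psi}.
\end{proof}

\section{Linear theory}

Along a solution, $v=u_t$ satisfies
\[
v_t=-Hv,\qquad H=-\Delta-5u^4 .
\]
The aim of this section is a bound on the growth of $\|v\|_2$.

\subsection{The two unstable modes}

Let $k>0$ be the unique solution of
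\begin{equation}\label{k}
k=\sum_{j\ne1}\frac{e^{-k|e_j-e_1|}}{|e_j-e_1|},
\end{equation}
and put $\omega_1=\sqrt{\lambda_0}/\mu$ and $\omega_2=k/d$. With
\[
Y_j=\mu^{-3/2}Z_-\Big(\frac{x-\xi_j}\mu\Big),\qquad\Psi_j=\mu^{-1}Z_0\Big(\frac{x-\xi_j}\mu\Big)=\frac{r_j^2-\mu^2}{\rho_j^3},
\]
we define the symmetric $H^2$ functions
\[
\Theta_1=\sum_jY_j,\qquad\Theta_2=d^{-1/2}\widetilde\Theta,\qquad\widetilde\Theta=\sum_j\Big(\Psi_j+\frac{e^{-\omega_2r_j}-1}{r_j}\Big).
\]
Their errors as eigenfunctions are $E_i=(H+\omega_i^2)\Theta_i$, $i=1,2$.

\begin{lemma}\label{modes}
For an admissible triple and $i=1,2$,
\[
\|\Theta_i\|_2\asymp1,\qquad\|\nabla\Theta_i\|_2\lesssim\omega_id^{-1/2},\qquad\|\sigma E_i\|_2\lesssim m\,\omega_id^{-1/2}.
\]
Along an admissible solution, also $\|\sigma\,\partial_t\Theta_i\|_2\lesssim m\,\omega_id^{-1/2}$.
\end{lemma}

\begin{proof}
We have $\|\Theta_1\|_2^2=N+o(1)$ and $\|\nabla\Theta_1\|_2\lesssim\mu^{-1}$. Lemma \ref{mod} gives $\|\sigma\partial_t\Theta_1\|_2\lesssim m\mu^{-1}$. Also $E_1=-\sum_j(5u^4-V_j)Y_j$. In $\Omega$, \eqref{pot} gives $|5u^4-V_1|\lesssim m\mu^{-1}$. Outside $\Omega$, the function $Y_1$ is exponentially small in $1/d$. Hence $\|\sigma E_1\|_2\lesssim m\mu^{-1}$.

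For $i=2$, note that $|\Psi_j-r_j^{-1}|\lesssim\mu^2r_j^{-1}\rho_j^{-2}$. Treating the regions $r_j\le d$ and $r_j\ge d$ separately, we find
\[
|\widetilde\Theta|\lesssim\rho^{-1}\sigma^{-2},\qquad|\nabla\widetilde\Theta|+|\partial_\mu\widetilde\Theta|+|\partial_d\widetilde\Theta|+d^{-1}|\widetilde\Theta|\lesssim\rho^{-2}\sigma^{-1}.
\]
Since $\|\rho^{-2}\|_2\asymp d^{-1}$, the bounds on $\nabla\Theta_2$ and $\partial_t\Theta_2$ follow. By dominated convergence, as $d\to0$,
\begin{equation}\label{Gamma}
d^{3/2}\Theta_2(dz)\to\Gamma(z):=\sum_j\frac{e^{-k|z-e_j|}}{|z-e_j|}\quad\text{in }L^2 .
\end{equation}
In particular $\|\Theta_2\|_2\asymp1$.

From $-\Delta\Psi_j=V_j\Psi_j$ we compute
\[
d^{1/2}E_2=\sum_jV_j(\Psi_j-\widetilde\Theta)-\Big(5u^4-\sum_jV_j\Big)\widetilde\Theta+\omega_2^2\sum_j(\Psi_j-r_j^{-1}).
\]
Consider the function
\[
\frac{e^{-\omega_2r_1}-1}{r_1}+\sum_{j\ne1}\frac{e^{-\omega_2r_j}}{r_j}.
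\]
It vanishes at $\xi_1$ by \eqref{k}, and its gradient is $O(d^{-2})$ in $\Omega$. It differs from $\widetilde\Theta-\Psi_1$ by $O(d)$ in $\Omega$. Therefore $|\widetilde\Theta-\Psi_1|\lesssim\rho/d^2$ in $\Omega$.

For $j\ne1$ we have $V_j\lesssim d^2\rho^{-2}$ and $|\Psi_j-\widetilde\Theta|\lesssim\rho^{-1}$ in $\Omega$. Using \eqref{pot} and $\sigma^{-2}\le d^2\rho^{-2}$, we conclude that
\[
d^{1/2}|E_2|\lesssim\frac{md^2}{r_1\rho^2}\quad\text{in }\Omega .
\]
As $\|\sigma r_1^{-1}\rho^{-2}\|_{L^2(\Omega)}\lesssim\mu^{-3/2}$, we get $\|\sigma E_2\|_2\lesssim md^{-3/2}$.
\end{proof}

Let
\[
a_i=\ip v{\Theta_i},\qquad a=(a_1,a_2),\qquad\cU^2=\omega_1^2a_1^2+\omega_2^2a_2^2 .
\]
Along an admissible solution, $a_i'=\omega_i^2a_i+\ip v{\partial_t\Theta_i-E_i}$. The last term is $O(m^2\omega_id^{-1/2})$, so
\begin{equation}\label{aeq}
(|a|^2)'\ge\cU^2-Cm^4/d .
\end{equation}
Since $\cU^2\gtrsim|a|^2/d^2$ and $m^4\lesssim d^{-1/5}$, we deduce that
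\begin{equation}\label{out}
(|a|^2)'>0\quad\text{whenever }|a|=1 .
\end{equation}

\subsection{The energy estimate}

For a symmetric $f$, write $\hat f(y)=\mu^{3/2}f(\xi_1+\mu y)$ and
\[
\ell_0(f)=\int\hat fP_1,\qquad\ell_1(f)=\int\hat fZ_-,\qquad\ell_2(f)=\int\hat fP_0 .
\]
The next lemma is proved in the Appendix.

\begin{lemma}\label{H1}
If $\mu/d$ is small, then every symmetric $f\in\dot H^1$ with $\ell_0(f)=\ell_1(f)=\ell_2(f)=0$ satisfies
\[
\int\Big(|\nabla f|^2-\sum_jV_jf^2\Big)\ge c\|\nabla f\|_2^2 .
\]
\end{lemma}

\begin{prop}\label{energy}
There is a constant $K$ such that, along an admissible solution,
\[
\frac d{dt}\big(\|v\|_2^2-K|a|^2\big)\lesssim\frac1d .
\]
\end{prop}

\begin{proof}
\emph{Step 1: decomposition.} As $d\to0$, the rescalings of $\Theta_0$, $\Theta_1$ and $(d/\mu)^{1/2}\Theta_2$ converge to $\partial_1w$, $Z_-$ and $Z_0$. The first two converge in $L^2_{\rm loc}$ and stay bounded in $L^2$. The third converges boundedly and pointwise. So the matrix of $\ell_0,\ell_1,\ell_2$ on these three functions tends to the identity. We can therefore write
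\[
v=\alpha_0\Theta_0+g,\qquad g=g_0+f,\qquad g_0=\alpha_1\Theta_1+\alpha_2\Theta_2,
\]
with $\ell_i(f)=0$ for $i=0,1,2$. Since $|\ell_i(v)|\lesssim m$, we have $|\alpha_0|\lesssim m$.

Put
\[
\cN^2=\|\nabla f\|_2^2+\omega_1^2\alpha_1^2+\omega_2^2\alpha_2^2 .
\]
Lemma \ref{modes} and Hardy's inequality $\|f/\rho\|_2\lesssim\|\nabla f\|_2$ give
\begin{equation}\label{g}
\|g_0\|_2+\|g/\sigma\|_2\lesssim d\cN,\qquad\|\nabla g\|_2\lesssim d^{-1/2}\cN,\qquad\|f\|_2\lesssim M+d\cN .
\end{equation}
By Lemma \ref{force}, $|\ip v{\Theta_0}|\lesssim1$. From $\alpha_0\|\Theta_0\|_2^2=\ip v{\Theta_0}-\ip g{\Theta_0}$ we get $|\alpha_0|\lesssim1+d\cN$. Hence
\begin{equation}\label{m}
m\lesssim1+d\cN .
\end{equation}

\emph{Step 2: the translation mode.} Differentiating $v=\Delta u+u^5$ gives
\begin{equation}\label{comm}
H\Theta_0=-X\cdot\nabla v+\cR,\qquad\cR=-\Delta X\cdot\nabla u-2\sum_i\partial_iX\cdot\nabla\partial_iu .
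\end{equation}
The term $\cR$ is supported in $\cA$. By \eqref{ann} and \eqref{g},
\[
\|\cR\|_2\lesssim d^{-3/2},\qquad|\ip{\cR}{\Theta_0}|\lesssim d^{-1},\qquad|\ip{\cR}g|\lesssim d^{-1/2}\cN .
\]
For every $h\in H^1$ we have $\ip{X\cdot\nabla h}h=-\frac12\int h^2\dv X$. Using this with $h=v$ and with $h=\Theta_0$, we find
\begin{align*}
|\ip{H\Theta_0}v|&\le|\ip{X\cdot\nabla v}v|+|\alpha_0\ip{\cR}{\Theta_0}|+|\ip{\cR}g|\lesssim m^2d^{-1}+d^{-1/2}\cN,\\
|\ip{H\Theta_0}{\Theta_0}|&\le|\alpha_0\ip{X\cdot\nabla\Theta_0}{\Theta_0}|+|\ip{X\cdot\nabla g}{\Theta_0}|+|\ip{\cR}{\Theta_0}|\lesssim md^{-1}+d^{-1/2}\cN .
\end{align*}
Since $\ip{Hv}v=\ip{Hg}g+2\alpha_0\ip{H\Theta_0}v-\alpha_0^2\ip{H\Theta_0}{\Theta_0}$, it follows that
\begin{equation}\label{step2}
\ip{Hv}v\ge\ip{Hg}g-Cm^3\big(d^{-1}+d^{-1/2}\cN\big).
\end{equation}

\emph{Step 3: the unstable modes.} The symmetry of $H$ and \eqref{comm} give, for $i=1,2$,
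\begin{align*}
\omega_i^2\ip{\Theta_i}{\Theta_0}&=\ip{E_i}{\Theta_0}-\ip v{\dv(X\Theta_i)}-\ip{\cR}{\Theta_i},\\
(\omega_1^2-\omega_2^2)\ip{\Theta_1}{\Theta_2}&=\ip{E_1}{\Theta_2}-\ip{E_2}{\Theta_1}.
\end{align*}
By Lemma \ref{modes}, we deduce
\[
\omega_i|\ip{\Theta_i}{\Theta_0}|+\omega_1|\ip{\Theta_1}{\Theta_2}|\lesssim md^{-1/2}.
\]
Lemma \ref{modes} and \eqref{g} also give
\[
|\alpha_i|\big(|\ip{E_i}g|+|\ip{E_i}{g_0}|\big)\lesssim md^{1/2}\cN^2 .
\]
Now $Hg_0=\sum_{i=1}^2\alpha_i(E_i-\omega_i^2\Theta_i)$ and $\ip{\Theta_i}g=a_i-\alpha_0\ip{\Theta_i}{\Theta_0}$. Therefore
\begin{align*}
-\ip{Hg_0}{g_0}&\ge c(\omega_1^2\alpha_1^2+\omega_2^2\alpha_2^2)-Cmd^{1/2}\cN^2,\\
|\ip{Hg_0}g|&\lesssim\cN\cU+m^2d^{-1/2}\cN+md^{1/2}\cN^2 .
\end{align*}
Lemma \ref{H1}, \eqref{pot}, Hardy's inequality and \eqref{g} give
\[
\ip{Hf}f\ge c\|\nabla f\|_2^2-Cmd^2\cN^2-CM^2 .
\]
We insert these three bounds in the identity
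\[
\ip{Hg}g=\ip{Hf}f+2\ip{Hg_0}g-\ip{Hg_0}{g_0}.
\]
Recall that $md^{1/2}$ is small and $M^2\le d^{-1}$. With \eqref{step2} and Young's inequality, we arrive at
\begin{equation}\label{low}
\ip{Hv}v\ge c\cN^2-C_1\cU^2-Cm^6/d .
\end{equation}

\emph{Step 4: conclusion.} Take $K=2C_1$. By \eqref{aeq} and \eqref{low},
\[
\big(\|v\|_2^2-K|a|^2\big)'\le-2c\cN^2+Cm^6/d .
\]
If $d\cN\le1$, then $m\lesssim1$ by \eqref{m}. If $d\cN>1$, then \eqref{m} gives $m^6/d\lesssim M^4d\,\cN^2=d^{4/5}\cN^2$, which is absorbed by the first term. In both cases the right side is at most $C/d$.
\end{proof}

\section{Solving the problem}\label{s6}

\subsection{Choice of initial data}

Let $R\ge1$ and $\theta=(\theta_1,\theta_2)\in\R^2$ with $|\theta|\le R$. In this subsection $d=d_0$, the constants do not depend on $R$, and $d_0$ is small depending on $R$. Define $\mu$ by
\[
sq/d=b+\theta_2d^{1/2}.
\]
Fix $L\ge2$ with $\operatorname{supp}u_*\subset B_L$, and put $\eta_d(x)=\eta(x/(2d))$. Set
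\begin{gather*}
\bar u=U+u_*-\theta_2d^{1/2}\eta_d+\theta_1\omega_1^{-2}\Theta_1,\qquad\phi_j=\bar u-w_j-\theta_1\omega_1^{-2}Y_j,\\
u_0^\theta=\eta\Big(\frac xL\Big)\Big[\bar u-\sum_j\eta\Big(\frac{x-\xi_j}\mu\Big)\phi_j\Big].
\end{gather*}
These functions are symmetric, belong to $C_c^\infty$, and depend continuously on $\theta$ in every $H^k$.

\begin{lemma}\label{data}
The triple $(u_0^\theta,\mu,d_0)$ is admissible, with strict inequalities in \eqref{adm}. There is $\gamma>0$, depending only on $N$, such that
\[
\|\psi-u_*\|_*\lesssim Rd_0^{1/2},\qquad\|v\|_2\lesssim R,\qquad a=(N\theta_1,\gamma\theta_2)+O(1).
\]
\end{lemma}

\begin{proof}
In $B(\xi_1,\mu)$ we have $u_0^\theta=w_1+\theta_1\omega_1^{-2}Y_1$. Since $Z_-$ is orthogonal to $P_0$ and $P_1$, conditions \eqref{orth} hold.

In $B$, up to a term that is exponentially small in $C^2$,
\[
\phi_1=\sum_{j\ne1}w_j+u_*-\theta_2d^{1/2}.
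\]
The choice of $\mu$ gives $\phi_1(\xi_1)=O(d)$. Therefore, in $B$,
\[
|\phi_1|\lesssim\rho/d,\qquad|\nabla\phi_1|\lesssim d^{-1},\qquad|D^2\phi_1|\lesssim d^{-2}.
\]
It follows that $\eta((x-\xi_1)/\mu)\phi_1$ is $O(d)$ in the norm $\|\cdot\|_*$, and its Laplacian is $O(1)$ in $L^2$. The cut-off at radius $L$ changes $\psi$ by $O(d)$ in $\|\cdot\|_*$ and $\Delta\psi$ by $O(d)$ in $L^2$. Also $\|d^{1/2}\eta_d\|_*+\|\omega_1^{-2}\Theta_1\|_*\lesssim d^{1/2}$. This proves the bound on $\psi-u_*$, and shows that
\[
\Delta\psi=\theta_1\omega_1^{-2}\Delta\Theta_1-\theta_2d^{1/2}\Delta\eta_d+O_{L^2}(1).
\]

In $\Omega$ write $u_0^\theta=w_1+h+\tilde\phi$, with $h=\theta_1\omega_1^{-2}Y_1$. Then $|\tilde\phi|\lesssim\min\{1,\rho/d\}$ and $|\tilde\phi|\lesssim|u_*|+d/(d+\rho)$. Hence
\[
\big|(u_0^\theta)^5-w_1^5-V_1h\big|\lesssim w_1^4|\tilde\phi|+|\tilde\phi|^5+w_1^3h^2+|h|^5 .
\]
The first two terms are $O(1)$ in $L^2(\Omega)$. The last two tend to zero in $L^2$ as $d\to0$, and so does $\sum_{j\ne1}w_j^5$ on $\Omega$. Since $(\Delta+V_1)Y_1=\omega_1^2Y_1$, we obtain
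\[
v=\theta_1\Theta_1-\theta_2d^{1/2}\Delta\eta_d+O_{L^2}(1).
\]
In particular $\|v\|_2\lesssim R$.

As $d\to0$, we have $\|\Theta_1\|_2^2\to N$. The products of $\Theta_1$ with $\Theta_2$ and with $d^{1/2}\Delta\eta_d$ tend to zero, because these functions live at different scales. Finally, let $\eta_2(z)=\eta(z/2)$. The function $1-\eta_2$ vanishes near the poles of $\Gamma$, and $\Delta\Gamma=k^2\Gamma$ away from them. So \eqref{Gamma} gives
\[
-\ip{d^{1/2}\Delta\eta_d}{\Theta_2}\to\int\Gamma\,\Delta(1-\eta_2)=k^2\int(1-\eta_2)\,\Gamma=:\gamma>0 .\qedhere
\]
\end{proof}

We now fix $R$, depending only on $N$ and $u_*$, so large that
\begin{equation}\label{deg}
|a|>1\quad\text{and}\quad a\cdot\theta>0\qquad\text{at }t=0,\text{ whenever }|\theta|=R .
\end{equation}

\subsection{A priori estimates}

Let $u^\theta$ be the solution with initial value $u_0^\theta$, and let $T(\theta)$ be its maximal existence time.

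\begin{prop}\label{boot}
Suppose that $u^\theta$ is admissible on $[0,t_1]$ and that $|a|\le1$ there. Then, on this interval,
\[
d\le\tfrac32d_0,\qquad\Big|\frac{sq}d-b\Big|+\|\psi-u_*\|_*\lesssim d_0^{3/20},\qquad\|v\|_2\le\tfrac12M .
\]
In particular, all inequalities in \eqref{adm} are strict.
\end{prop}

\begin{proof}
The bound on $d$ follows from \eqref{Dlaw}. The bound on $\psi-u_*$ follows from \eqref{psi} and Lemma \ref{data}. Then \eqref{outer} gives the bound on $sq/d$.

We integrate Proposition \ref{energy}, and use $|a|\le1$ and \eqref{Dlaw}. This gives
\[
\|v(t)\|_2^2\lesssim1+\int_0^t\frac{d\tau}{d(\tau)}\lesssim1+\log\frac{D(0)}{D(t)}\lesssim\log\frac1{d(t)} .
\]
For small $d_0$, this implies $\|v\|_2^2\le\frac14d^{-1/10}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

By Lemmas \ref{mod} and \ref{data}, each $u^\theta$ is admissible for a short time. If $|a(0)|\ge1$, put $t_*(\theta)=0$. Otherwise, let $t_*(\theta)$ be the supremum of the times $t_1<T(\theta)$ such that $u^\theta$ is admissible and $|a|<1$ on $[0,t_1]$.

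Suppose that $0<t_*(\theta)<T(\theta)$. Then $u^\theta$ is bounded on $[0,t_*]$, so $\mu$ and $d$ are bounded below on $[0,t_*)$. By Lemma \ref{mod} they extend to $t_*$. Proposition \ref{boot} and Lemma \ref{mod} show that $u^\theta$ remains admissible slightly beyond $t_*$. Hence $|a(t_*)|=1$.

Assume now that $t_*(\theta)<T(\theta)$ for every $|\theta|\le R$. The inequalities in \eqref{adm} are strict on $[0,t_*(\theta)]$. So $\mu$, $d$ and $a$ are defined and continuous in $(t,\theta')$, for $\theta'$ near $\theta$ and $t$ in a slightly longer interval. By \eqref{out}, $|a|$ crosses the value $1$ transversally, and thus $t_*$ is continuous. Therefore
\[
\theta\mapsto\frac{a(t_*(\theta))}{|a(t_*(\theta))|}
\]
is a continuous map from the disc $|\theta|\le R$ to the unit circle. By \eqref{deg}, its restriction to the boundary has degree one. This is impossible.

Hence there is $\theta$ with $t_*(\theta)=T(\theta)=:T$. The solution $u=u^\theta$ is admissible on $[0,T)$. Since $D>0$ and $D'\le-c$, we have $T\lesssim d_0$. As $T$ is finite, $\|u(t)\|_\infty\to\infty$. The remainder $\psi$ is bounded, so $\mu\to0$, and with it $d\to0$ and $D\to0$.

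By \eqref{psi}, $\psi(t)$ converges in $\|\cdot\|_*$ to a limit $\psi_T$. Proposition \ref{boot} gives $\|\psi_T-u_*\|_*\lesssim d_0^{3/20}$. For small $d_0$ we thus have $T<\varepsilon$, $\|\psi_T-u_*\|_*<\varepsilon$ and $b_T>0$. By \eqref{outer} and \eqref{Dlaw}, as $t\to T$,
\[
\frac{sq}d\to b_T,\qquad D'\to-\frac{2\pi b_T^2}{E_0s}=-\frac{8b_T^2}{\sqrt3\,\pi s}.
\]
Since $D/d\to1$ and $q^2=\sqrt3\,\mu$, the stated laws for $d$ and $\mu$ follow.

The remaining assertions follow from $u=U+\psi$. Indeed, $\|u\|_\infty=\sqrt3/q+O(1)$, and $U$ is bounded away from the origin. The measures $|\nabla w_j|^2dx$ concentrate at the origin. The cross terms $\int|\nabla w_i||\nabla w_j|$, $i\ne j$, and $\int|\nabla w_j||\nabla\psi|$ tend to zero, because $\mu/d\to0$ and $\psi(t)$ converges in $\dot H^1$. \qed

\appendix
\section{Proofs of technical lemmas}

Write $V=5w^4$.

\begin{proof}[Proof of Lemma \ref{H2}]
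If the estimate fails, there are $\zeta_k$ with $\|\Delta\zeta_k\|_2+|\zeta_k(0)|=1$ for which the right side tends to zero. By \eqref{morrey}, the $\zeta_k$ are equicontinuous and $|\zeta_k|\lesssim1+|y|^{1/2}$. Along a subsequence they converge locally uniformly to a function $\zeta$, and $V\zeta_k\to V\zeta$ in $L^2$. The limit solves $L_0\zeta=0$, is even in $y_2$ and $y_3$, and is orthogonal to $P_0$ and $P_1$.

We have $|V\zeta|\lesssim(1+|y|)^{-7/2}$, so $\zeta_1=(-\Delta)^{-1}(V\zeta)$ is bounded and belongs to $\dot H^1$. The difference $\zeta-\zeta_1$ is harmonic with sublinear growth, hence equal to a constant $\zeta_\infty$. Then $L_0\zeta_1=\zeta_\infty V$. Testing with $Z_0\in\dot H^1$ gives
\[
0=\zeta_\infty\int VZ_0=4\pi\zeta_\infty .
\]
So $\zeta$ lies in the kernel of $L_0$ in $\dot H^1$. By evenness it is a combination of $Z_0$ and $\partial_1w$, and by orthogonality it is zero. Thus $\zeta_k(0)\to0$, and $\Delta\zeta_k=-L_0\zeta_k-V\zeta_k\to0$ in $L^2$. This is a contradiction.
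\end{proof}

\begin{proof}[Proof of Lemma \ref{H1}]
Suppose the lemma fails. Then there are parameters with $\mu_k/d_k\to0$, and functions $f_k$ as in the statement, such that
\[
\|\nabla f_k\|_2=1,\qquad N\int V_1f_k^2\ge1-o(1).
\]
Along a subsequence, $\mu_k^{1/2}f_k(\xi_1+\mu_k\,\cdot)$ converges weakly in $\dot H^1$ to a function $f$. The form $\int Vf^2$ is weakly continuous on $\dot H^1$, so $\int Vf^2\ge1/N$. By symmetry $\int_\Omega|\nabla f_k|^2=1/N$. The rescaled wedges exhaust $\R^3$, so $\int|\nabla f|^2\le1/N$.

Thus $f\ne0$ and $\int(|\nabla f|^2-Vf^2)\le0$. Moreover, $f$ is even in $y_2$ and $y_3$, and orthogonal to $Z_-$, $P_0$ and $P_1$. The quadratic form of $L_0$ is nonnegative on functions in $\dot H^1$ orthogonal to $Z_-$, so $f$ is a minimizer there. Hence $L_0f$ is a multiple of $Z_-$, and testing with $Z_-$ shows that $L_0f=0$. Evenness and orthogonality to $P_0,P_1$ give $f=0$, a contradiction.
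\end{proof}

\medskip
\noindent\textbf{Correction to Proposition \ref{ell}.} The first inequality in \eqref{outer} should read $\|\Delta\psi-v\|_2\lesssim m$, as proved in \eqref{lap}. The paper uses only its consequence $\|\Delta\psi\|_2\lesssim M$.

\end{document}
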